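# A linear bound for the Fitting height in terms of a Carter subgroup

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dade proved in 1969 that the Fitting height of a finite solvable group is at most exponential in the composition length of a Carter subgroup, and he conjectured a linear bound. We prove the linear bound, and extend it to the generalized Fitting height of every finite group that has a Carter subgroup. We also obtain linear bounds for all fixed-point-free nilpotent operator groups, for all fixed-point-free coprime operator groups, and in Thompson's problem on $p$-groups acting on $p$-solvable groups, including $p=2$.

## 1. Introduction

All groups are finite. A *Carter subgroup* is a self-normalizing nilpotent subgroup. Write $\ell(n)$ for the number of prime factors of $n$, counted with multiplicity, and put $\ell(G)=\ell(|G|)$. Let $h^*(G)$ be the generalized Fitting height of $G$. For solvable $G$ it equals the Fitting height $h(G)$.

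Carter [3] proved that a solvable group has exactly one conjugacy class of Carter subgroups. Vdovin [18] proved that every finite group has at most one. So a Carter subgroup $C$, when it exists, is an invariant of $G$, and one wants to know how strongly it controls $G$.

### Previous results

- Dade [4] proved that $h(G)\le 10(2^{\ell(C)}-1)-4\ell(C)$ for solvable $G$, and conjectured a linear bound. Guo and Vdovin [10] showed that $h^*(G)$ is bounded in terms of $\ell(C)$ for arbitrary $G$.
- If a nilpotent group $A$ acts on $G$ with $C_G(A)=1$, then $A$ is a Carter subgroup of $GA$. Here a linear bound was open even for cyclic $A$ (see [15]). The best result for cyclic $A$ is Jabara's bound $h(G)\le 7\ell(A)^2$ [13]. For general nilpotent $A$ only Dade's exponential bound was known. Ercan and Güloğlu obtained linear bounds under additional hypotheses [5, 9].
- For coprime actions of a *solvable* group $A$, Turull [17] proved that $h(G)\le 2\ell(A)+h(C_G(A))$.
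- Thompson asked for a bound on the $p$-length of a $p$-solvable group on which a $p$-group $A$ acts, fixed-point-freely on every invariant $p'$-section. Rae, and Hartley and Rae, solved this for odd $p$ and for cyclic $A$ (see [11, 14]).

### New results

**Theorem A.** *There is an absolute constant $K$ such that*
$$h^*(G)\le K\,\ell(C)$$
*for every finite group $G$ with a Carter subgroup $C$.*

Linear growth is best possible, because there are fixed-point-free actions of nilpotent groups $A$ with $h(G)=\ell(A)$ arbitrarily large [8].

Theorem A follows from a statement about arbitrary subgroups. Let $A\le G$. Call a chief factor of $G$ *$A$-exceptional* if it is nonabelian, or if it is abelian and has a trivial composition factor as an $A$-module.

**Theorem B.** *There is an absolute constant $K_0$ with the following property. Let $A$ be any subgroup of a finite group $G$, and let $r$ be a prime. Let $e$ be the number of factors in a chief series of $G$ that are $A$-exceptional and are not $r$-groups. Then*
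$$h^*(G)\le K_0\,(\ell(A)+e+1).$$

When $A$ acts on $G$, let $\mathbf c(G;A)$ be the number of factors centralized by $A$ in an $A$-composition series of $G$. This is the *fixing size* of [9].

**Corollary C.** *Let a group $A\ne1$ act on a group $G$.*

1. *If $A$ is nilpotent and $C_G(A)=1$, then $h(G)\le K\ell(A)$.*
2. *If $G$ is solvable, then $h(G)\le K(\ell(A)+\mathbf c(G;A))$. In particular, if also $(|A|,|G|)=1$ and $C_G(A)=1$, then $h(G)\le K\ell(A)$, whether or not $A$ is solvable.*
3. *Let $p$ be any prime. If $G$ is $p$-solvable and $A$ is a $p$-group acting fixed-point-freely on every $A$-invariant $p'$-section of $G$, then $G$ is solvable and $h(G)\le K\ell(A)$.*

The constants are effective but very large. We do not settle the sharper conjecture that $h(G)\le\ell(A)$ for nilpotent or coprime fixed-point-free actions. For solvable $G$, the proofs of Theorems A and B do not use the classification of finite simple groups.

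### The method

The classical approach passes to the centralizer of a normal subgroup of $A$ of prime order and uses induction. We keep $A$ fixed, and assign to each subgroup $H\le G$ the average of $2^{\ell(A^g\cap H)}$ over $g\in G$.

Let $\Phi(s)$ be the largest such average among the subgroups $H$ that do not contain the $s$-th term of the lower Fitting series. Then $\Phi$ is nonincreasing and lies between $1$ and $2^{\ell(A)}$. We show that if $\Phi$ is almost constant on an interval of a certain absolute length, then that interval contains an $A$-exceptional chief factor. On every other interval of this length, $\Phi$ drops by a fixed factor. This can happen only $O(\ell(A))$ times.

## 2. Notation and quoted facts

Groups act on the right, and $B_x$ is the stabilizer of $x$ in $B$. The symbol $\mathbb E$ denotes a uniform average unless stated otherwise. We write $\operatorname{fpr}(a)$ for the proportion of points fixed by $a$. Put
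$$w(B)=2^{\ell(B)}.$$
If $B_1$ is a proper subgroup of $B$, then $2\le w(B)/w(B_1)\le |B:B_1|$.

A group $X$ is *quasinilpotent* if $X=F^*(X)$. Put $R_0(G)=G$, and let $R_{i+1}(G)$ be the smallest normal subgroup of $R_i(G)$ with quasinilpotent quotient. Quasinilpotent groups form a Fitting formation. Hence $h^*(G)$ is the least $h$ with $R_h(G)=1$, and $R_i$ commutes with epimorphisms. Also $R_j(R_i(G))=R_{i+j}(G)$ and $R_{i+1}(G)\le R_i(G)'$. For solvable $G$ this is the lower Fitting series.

We use standard character theory [12, 16] and the following facts.

**(F1)** If a nilpotent group $B$ acts on an abelian group $V$ with a trivial composition factor, then $C_V(B)\neq0$ and $[V,B]<V$.

Indeed, we may assume that $V$ is a $p$-group. Then $V=C_V(B_{p'})\oplus[V,B_{p'}]$. The first summand is nonzero, and $B$ acts on it as a $p$-group.

**(F2)** The image of a Carter subgroup in a quotient group is a Carter subgroup. See [3] for solvable groups and [18, §5.7] in general.

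The remaining facts rest on the classification and are needed only for nonsolvable groups.

**(F3)** A group admitting a fixed-point-free nilpotent group of automorphisms is solvable [2].

**(F4)** The outer automorphism group of a simple group is solvable of derived length at most $3$ [7]. Consequently, if $L$ acts on a quasisimple group $T$ and induces all its inner automorphisms, then $R_4(L)$ centralizes $T$.

**(F5)** Let $T$ be nonabelian simple, and let $D\ge3$ be the least degree of a nontrivial irreducible complex character of $T$. Then every prime $\rho$ dividing $|\operatorname{Aut}T|$ satisfies $\rho\le 2D+1\le D^2$.

If $\rho$ divides $|T|$, this is the theorem of Feit and Thompson [6]. Otherwise $\rho$ is odd and $T$ is of Lie type over a field of order $q^\rho$ [7, Theorem 7.1.2]. A Zsigmondy prime divisor of $q^\rho-1$ then divides $|T|$ and exceeds $\rho$.

**Constants.** Put $\eta=10^{-4}$ and $d_0=2^{50}$. For $d\ge d_0$ we have
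$$4\sqrt d\le2^{\sqrt d/400},\quad 2000(\log_2d)^2\le\sqrt d,\quad 16\log_2d\le d,\quad d^2<2^{d/20},\quad \frac{16}{\sqrt d}\le\eta. \tag{1}$$
Fix $k_0$ such that every permutation group of degree at most $d_0^2$ has $h^*\le k_0$, and put $k=k_0+6$. Thus, if $L$ acts on $\Omega$ and $R_{k_0}(L)$ acts nontrivially, then $|\Omega|>d_0^2$.

## 3. Primitive actions of groups of large height

We compare a primitive action with an action on a much smaller set $\Omega$. Throughout, $\mu(a)$ denotes the proportion of points of $\Omega$ *moved* by $a$.

**Lemma 1.** *Let $M$ be a nonabelian normal subgroup of $S$. There is $Q\trianglelefteq S$ with $Q\le M$ and $[Q,M]\neq1$ such that $Q$ is either nilpotent of class at most $2$ or a central product of quasisimple groups.*

*Proof.* Take $Q$ minimal among the normal subgroups of $S$ contained in $M$ but not in $Z(M)$. If $Q'<Q$, then $Q'\le Z(M)$, so $Q$ has class at most $2$. Otherwise $Q$ is a perfect central extension of the nonabelian chief factor $Q/(Q\cap Z(M))$. ∎

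**Lemma 2.** *Let $Y$ be a finite $\mathbb F_p$-space, let $S\le GL(Y)$ be irreducible, and let $L\trianglelefteq S$ satisfy $R_{k-1}(L)\ne1$. Then there are an integer $d>d_0$ and a transitive $S$-set $\Omega$, on which $L$ acts nontrivially, such that the following hold with $y=|Y|^{1/d}$:*

*(a) $|\Omega|\le d^2$ and $y\ge p$;*

*(b) $|Y:C_Y(a)|\ge y^{d\mu(a)/5}$ for all $a\in S$;*

*(c) every prime divisor of $|S|$ is at most $\max(y,d^2)$.*

*Proof.* Put $L_1=R_{k_0}(L)$ and $M=R_4(L_1)=R_{k-2}(L)$. Then $M$ is nonabelian. Choose $Q$ by Lemma 1.

Let $Y=Y_1\oplus\dots\oplus Y_m$ be the decomposition into homogeneous $Q$-components. These are permuted transitively by $S$. Let $Q_i\neq1$ be the image of $Q$ in $GL(Y_i)$. Its $\mathbb F_p$-span is a matrix algebra $M_f(F_i)$, whose centre $F_i$ is a field of order $q$, say. The centralizer of this algebra is $\mathcal A_0=\operatorname{End}_Q(Y_i)\cong M_{f_0}(F_i)$, and $|Y_i|=q^{f_0f}$. The numbers $q,f,f_0$ do not depend on $i$.

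*Case N: $Q$ is nilpotent of class at most $2$.* Since $O_p(S)=1$, $Q$ is a $p'$-group. The centre $Z(Q_i)\le F_i^\times$ is cyclic and has index $f^2$ in $Q_i$ [12, Theorem 2.31]. Put $\Omega_i=Q_i/Z(Q_i)$ and $d=mf$. Then $y=q^{f_0}$.

*Case E: $Q$ is a central product of quasisimple groups.* Let $\Omega_i=\{T_1,\dots,T_n\}$ be the set of components of $Q_i$, and put $d=mn$. The $F_i$-span $\mathcal A_j$ of $T_j$ is semisimple by Clifford's theorem, and its centre is central in the span of $Q_i$. Hence $\mathcal A_j\cong M_{f_j}(F_i)$ with $f_j\ge2$, and
$$\operatorname{End}_{F_i}(Y_i)=\mathcal A_0\otimes\mathcal A_1\otimes\dots\otimes\mathcal A_n .$$
For $0\le j\le n$ we have $f_0f_1\cdots f_n\ge2^{n-1}f_j\ge nf_j$, so $q^{f_j}\le y$.

In both cases $y\ge q\ge p$, and $S$ acts on the disjoint union $\Omega^*$ of the sets $\Omega_i$, with $|\Omega^*|\le d^2$.

Suppose that $L_1$ acts trivially on $\Omega^*$. Then it stabilizes each $Y_i$. In Case N, $L_1'$ centralizes both $Z(Q_i)$ and $Q_i/Z(Q_i)$, so $L_1''$ centralizes $Q_i$. In Case E, $R_4(L_1)$ centralizes $Q_i$ by (F4). In either case $[Q,M]=1$, a contradiction.

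So we can choose an $S$-orbit $\Omega\subseteq\Omega^*$ on which $L_1$ acts nontrivially. Then $d^2\ge|\Omega|>d_0^2$, and (a) holds.

*Proof of (b).* The orbit $\Omega$ meets all the $\Omega_i$ in the same number of points. So $a$ moves a point of $\Omega_i$ for at least $\mu(a)m$ indices $i$. On the sum of the components $Y_i$ not stabilized by $a$, the fixed space of $a$ has at most half the dimension. It therefore suffices to prove the following: if $a$ stabilizes $Y_i$ and acts nontrivially on $\Omega_i$, then $a-1$ has rank at least $\frac15\dim Y_i$ on $Y_i$.

For every $u\in\operatorname{End}(Y_i)$ we have $\operatorname{rank}(u^a-u)\le2\operatorname{rank}(a-1)$. So it is enough to find $u$ with $\operatorname{rank}(u^a-u)\ge\frac25\dim Y_i$.

In Case N, choose $u\in Q_i$ with $v=u^{-1}u^a\notin Z(Q_i)$. Then $v$ is conjugate to $vz$ for some nontrivial scalar $z\in Z(Q_i)$. The fixed spaces of $v$ and $vz$ have equal dimension and zero intersection. Hence $\operatorname{rank}(u^a-u)=\operatorname{rank}(v-1)\ge\frac12\dim Y_i$.

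In Case E, say $T_1^a=T_2$. Choose an idempotent $u\in\mathcal A_1$ of rank $\beta\dim Y_i$, with $\frac13\le\beta\le\frac12$. Then $u^a$ is an idempotent of the same rank in the different tensor factor $\mathcal A_2$. So $u^a-u$ has rank $2\beta(1-\beta)\dim Y_i\ge\frac49\dim Y_i$.

*Proof of (c).* Let $a\in S$ have prime order $\rho>d^2$. It acts trivially on $\Omega^*$ and nontrivially on some $Y_i$. If it acts nontrivially on $F_i$, then $\rho\le\log_2q\le y$. So assume that $a$ is $F_i$-linear on $Y_i$.

In Case N, the automorphisms of $Q_i$ that are trivial on $Z(Q_i)$ and on $Q_i/Z(Q_i)$ form the group $\operatorname{Hom}(Q_i/Z(Q_i),Z(Q_i))$, of order at most $f^2<\rho$. So $a$ centralizes $Q_i$. Then $\rho$ divides $|GL_{f_0}(q)|$, and $\rho\le y$.

In Case E, $a$ normalizes every $\mathcal A_j$. Either it acts on $Y_i$ as an element of $F_i^\times$, or $\rho$ divides some $|PGL_{f_j}(q)|$. Again $\rho\le y$. ∎

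The next lemma is needed only for nonsolvable groups.

**Lemma 3.** *Let $N=T_1\times\dots\times T_n$ be a transitive subgroup of $\operatorname{Sym}(X)$, where each $T_i$ is isomorphic to the nonabelian simple group $T$. Let $D$ be as in (F5). Then $|X|\ge D^{n/2}$. If $a\in\operatorname{Sym}(X)$ normalizes $N$ and moves $m$ of the factors $T_i$, then $\operatorname{fpr}(a)\le D^{-m/24}$.*

*Proof.* Let $\pi$ be the permutation character of $N$. Choose $\theta=\theta_1\otimes\dots\otimes\theta_n\in\operatorname{Irr}(N)$ at random, with probability $\langle\pi,\theta\rangle\theta(1)/|X|$. Then $\operatorname{fpr}(u)=\mathbb E_\theta\,\theta(u)/\theta(1)$ for $u\in N$.

For a set $J$ of indices, the orbits of $T_J=\prod_{j\in J}T_j$ have a common size $n_J$, and
$$\Pr[\theta_j=1\text{ for all }j\in J]=1/n_J .$$
In particular, each $\theta_j$ is nontrivial with probability at least $\frac12$. So some constituent $\theta$ of $\pi$ has $\theta_j\neq1$ for at least half of the $j\in J$. The character $\bigotimes_{j\in J}\theta_j$ occurs in the permutation character of a $T_J$-orbit. Hence $n_J\ge D^{|J|/2}$, which includes the first assertion.

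Choose a set $I$ of at least $m/3$ indices with $I\cap I^a=\emptyset$. Let $u,v$ be independent uniform elements of $T_I$. By the Cauchy–Schwarz inequality,
$$\operatorname{fpr}(a)^2\le\mathbb E_x\Pr_{u,v}[a^u\text{ and }a^v\text{ fix }x]\le\mathbb E_{u,v}\operatorname{fpr}\big((a^v)^{-1}a^u\big)=\mathbb E_u\operatorname{fpr}\big((u^{-1})^au\big).$$
Fix $\theta$. By orthogonality, the average over $u$ of $\theta((u^{-1})^au)/\theta(1)$ is a product over $i\in I$ of factors, each equal to $0$ or to $\theta_i(1)^{-2}$. The $i$-th factor is at most $D^{-2}+\mathbf 1[\theta_i=1]$. Averaging over $\theta$ and using $D\ge 3$ gives
$$\operatorname{fpr}(a)^2\le\sum_{J\subseteq I}\frac{D^{-2|I\setminus J|}}{n_J}\le(D^{-2}+D^{-1/2})^{|I|}\le D^{-|I|/4}\le D^{-m/12}.\qquad∎$$

**Proposition 4.** *Let $S$ act transitively on $X$, and let $L\trianglelefteq S$. Suppose that $X$ has a primitive quotient $\bar X$ on which $R_k(L)$ acts nontrivially. Then there are an integer $d>d_0$ and a transitive $S$-set $\Omega$, on which $L$ acts nontrivially, such that $|\Omega|\le d^2$, $|X|\ge2^{d/2}$, and, with $\varepsilon=d^{-1/2}$,*
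$$(1-\varepsilon)\,\mathbb E_{x\in X}\,w(B_x)\le\mathbb E_{x\in X,\,\omega\in\Omega}\,w(B_x\cap B_\omega)+\varepsilon\,\mathbb E_{\omega\in\Omega}\,w(B_\omega) \tag{2}$$
*for every subgroup $B\le S$.*

*Proof.* Bars denote the groups induced on $\bar X$. We first find $d$, $\Omega$ and a real number $y\ge2$ such that, in addition to the size conditions,
$$\operatorname{fpr}_{\bar X}(a)\le y^{-d\mu(a)/50}\ \ (a\in S),\qquad\text{every prime dividing }|\bar S|\text{ is at most }\max(y,d^2). \tag{3}$$
Let $N\le R_k(\bar L)$ be a minimal normal subgroup of $\bar S$. It is transitive on $\bar X$.

Suppose that $N$ is abelian. Then it is regular, and $\bar S/N$ acts faithfully and irreducibly on it. The group $R_{k-1}(\bar L)$ is nonabelian, so it is not contained in $N$. Apply Lemma 2 with $Y=N$. An element $a$ fixes either no point or $|C_N(a)|$ points of $\bar X$. So (3) holds, and $|\bar X|=y^d$.

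Suppose that $N=T_1\times\dots\times T_d$ is nonabelian. Take $\Omega=\{T_1,\dots,T_d\}$ and $y=D^2$. The group $R_{k-4}(\bar L)$ acts nontrivially on $\Omega$, since otherwise $R_k(\bar L)$ would centralize $N$ by (F4). Hence $d>d_0$. Lemma 3 gives $|\bar X|\ge2^{d/2}$ and the first part of (3). The group $C_{\bar S}(N)$ is semiregular, so its order divides $|N|$. The quotient $\bar S/C_{\bar S}(N)$ embeds in $\operatorname{Aut}(T_1)\wr\operatorname{Sym}(d)$. So (F5) gives the second part of (3).

Now fix $B\le S$. Call $z\in\bar X$ *bad* if more than $\varepsilon|\Omega|$ points of $\Omega$ are not fixed by the group $B_z$. Each such point is moved by at least half of the elements of $B_z$. So for bad $z$ the average of $\mu$ over $B_z$ exceeds $\varepsilon/2$. It follows that at least $\frac\varepsilon4|B_z|$ elements $a\in B_z$ have $\mu(a)\ge\varepsilon/4$.

Counting these pairs $(z,a)$, and using (3) and (1), we get
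$$\mathbb E_z\frac{\mathbf 1[z\text{ bad}]}{|B:B_z|}\le\frac4\varepsilon\,y^{-\varepsilon d/200}\le y^{-\sqrt d/400}.$$

Put $\alpha=1/(2\log_2d\cdot\log_2y)\le 1$. The index $|B:B_z|$ divides $|\bar S|$, so its prime factors are at most $2^{1/\alpha}$. Therefore $w(B_z)/w(B)\le|B:B_z|^{-\alpha}$. By Jensen's inequality and (1),
$$\mathbb E_z\big[\mathbf 1[z\text{ bad}]\,w(B_z)\big]\le 2^{-\sqrt d/(800\log_2d)}\,w(B)\le d^{-5/2}w(B)\le\varepsilon\,\mathbb E_\omega w(B_\omega).$$
The last step uses $|B:B_\omega|\le d^2$.

If $x\in X$ lies over $z$, then $B_x\le B_z$. So the points $x$ over bad points contribute at most $\varepsilon\,\mathbb E_\omega w(B_\omega)$ to $\mathbb E_xw(B_x)$. For any other $x$, the group $B_x$ fixes at least $(1-\varepsilon)|\Omega|$ points of $\Omega$, so $(1-\varepsilon)w(B_x)\le\mathbb E_\omega w(B_x\cap B_\omega)$. Adding the two estimates proves (2). ∎

## 4. The potential

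In Sections 4 and 5 we fix $A\le G$ and write $R_i=R_i(G)$ and $h=h^*(G)$. For $H\le G$ and $0\le s<h$, define
$$\phi(H)=\mathbb E_{g\in G}\,w(A^g\cap H),\qquad \Phi(s)=\max\{\phi(H):R_s\not\le H\},\qquad \delta_s(H)=1-\frac{\phi(H)}{\Phi(s)}.$$
The function $\phi$ is invariant under conjugation and nondecreasing under inclusion. The function $\Phi$ is nonincreasing, and $1\le\Phi(s)\le2^{\ell(A)}$.

The *depth* of $H$ is the least $t$ with $R_t\le H$. We write $H_G$ for the core of $H$ in $G$.

Suppose that $H,R_s\le S\le G$, and let $X$ be the coset space of $H$ in $S$. Suppose also that $R_{s+k}$ acts nontrivially on a primitive quotient of $X$. Apply Proposition 4 with $L=R_s$. The set $\Omega$ does not depend on $B$, so we may take $B=A^g\cap S$ and average over $g$. For any $\omega_0\in\Omega$ this gives
$$(1-\varepsilon)\phi(H)\le\mathbb E_{x,\omega}\,\phi(S_x\cap S_\omega)+\varepsilon\,\phi(S_{\omega_0}),\qquad R_s\not\le S_{\omega_0}. \tag{4}$$

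The first consequence is that $\Phi(s)$ is almost attained by a subgroup of depth close to $s$.

**Lemma 5.** *For $0\le s<h$ there is a subgroup $H$ of depth $t$, with $s<t\le s+k$, such that $\delta_s(H)\le\eta$.*

*Proof.* We construct subgroups $H_1,H_2,\dots$, each maximal subject to not containing $R_s$. Choose $H_1$ with $\phi(H_1)=\Phi(s)$. If $R_{s+k}\le H_j$, stop.

Otherwise put $S=H_jR_s$. By the maximality of $H_j$, the coset space $X_j$ of $H_j$ in $S$ is primitive. The group $R_{s+k}$ acts nontrivially on it. Let $d_j$ and $\Omega_j$ be given by Proposition 4, and let $\omega_0\in\Omega_j$. Choose $H_{j+1}\ge S_{\omega_0}$ maximal subject to not containing $R_s$. The right side of (4) is at most $(1+\varepsilon)\phi(S_{\omega_0})$, so
$$\phi(H_{j+1})\ge(1-2d_j^{-1/2})\,\phi(H_j).$$

If the process does not stop at $H_{j+1}$, then
$$2^{d_{j+1}/2}\le|X_{j+1}|=|R_s:R_s\cap H_{j+1}|\le|\Omega_j|\le d_j^2 .$$
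By (1) this gives $d_{j+1}\le d_j/4$. All $d_j$ exceed $d_0$. Hence the process stops, and $\sum_j2d_j^{-1/2}\le4d_0^{-1/2}\le\eta$. The last subgroup has the required properties. ∎

The second consequence is that the stabilizer of a point can be replaced by the pointwise stabilizer of an orbit, with a controlled loss.

**Lemma 6.** *Let $H\le G$ and $N\trianglelefteq G$, with $N\le R_{s+k}$ and $N\not\le H$. Put $S=HN$, and let $X$ be the coset space of $H$ in $S$. Suppose that $N$ induces on $X$ a nilpotent group of class at most $2$. Then the kernel $H^\circ$ of the action of $S$ on $X$ satisfies*
$$\delta_s(H^\circ)\le8\,\delta_s(H)+\eta .$$

*Proof.* We first show that every $a\in S\setminus H^\circ$ fixes at most $\frac34$ of the points of $X$.

Let $\bar N$ be the transitive group induced by $N$. Its centre is semiregular. Suppose that $1\ne n\in\bar N$ fixes a point $x$, so that $n$ is not central. For $u\in\bar N$, the element $n$ fixes $x^u$ if and only if the central element $n^{-1}unu^{-1}$ fixes $x$. This happens if and only if $u$ centralizes $n$. Thus $\operatorname{fpr}(n)\le\frac12$ for all $1\neq n\in\bar N$.

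Now suppose that $\operatorname{fpr}(a)>\frac34$. For each $u\in\bar N$, the permutation $a^{-1}a^u\in\bar N$ fixes more than half of the points, so it is trivial. Hence $a$ centralizes a transitive group and has a fixed point. So $a\in H^\circ$, as claimed.

It follows that every subgroup $B\le S$ satisfies
$$\mathbb E_xw(B_x)\le\tfrac78w(B)+\tfrac18w(B\cap H^\circ). \tag{5}$$
Indeed, equality holds if $B\le H^\circ$. Otherwise $w(B_x)\le w(B)/2$ for at least a quarter of the points $x$.

If $R_s\le S$, then (4) is available, because $N\le R_{s+k}$ is transitive on every primitive quotient of $X$. If $R_s\not\le S$, then (4) holds trivially, with $\Omega$ a single point and $\varepsilon=0$. In both cases $16\varepsilon\le\eta$, and $\phi(H)$ and $\phi(S_{\omega_0})$ are at most $\Phi(s)$.

Apply (5) to $B=A^g\cap S_\omega$, average over $g$ and $\omega$, and substitute in (4). We obtain
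$$\phi(H)\le\left(\tfrac78+2\varepsilon\right)\Phi(s)+\tfrac18\phi(H^\circ).$$
This rearranges to $\delta_s(H^\circ)\le8\delta_s(H)+16\varepsilon$. ∎

## 5. Producing a trivial composition factor

**Proposition 7.** *Let $H\le G$ have depth $t\ge s+k+5$. Suppose that $R_{t-3}/R_t$ is solvable and $\delta_s(H)\le20\eta$. Then there exist:*

*(i) an abelian $A$-exceptional chief factor $V$ of $G$ lying between $R_{t-1}\cap H_G$ and $R_{t-1}$;*

*(ii) a subgroup $H^+$ of depth $t-1$, with core $C_G(V)$, such that $\delta_s(H^+)\le8\delta_s(H)+\eta$.*

*Proof.* **Step 1: the chief factor.** Put $J=R_{t-1}\cap H_G$, so that $J\ge R_t$. The group $R_{t-1}/J$ is nilpotent, and $(H\cap R_{t-1})/J$ is a proper subgroup of it. Hence $H$ does not cover $R_{t-1}/JR_{t-1}'$. So $G$ has a chief factor $V=N_1/N_0$ with
$$JR_{t-1}'\le N_0<N_1\le R_{t-1},\qquad N_1\not\le HN_0 .$$
It is an elementary abelian $p$-group for some prime $p$, and $R_{t-1}$ centralizes it.

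The group $R_{t-2}$ does not centralize $V$. Suppose it did, and apply (F1) to the nilpotent group $R_{t-2}/R_{t-1}$ acting on $R_{t-1}/JR_{t-1}'$. This gives $[R_{t-1},R_{t-2}]<R_{t-1}$. But $R_{t-2}/[R_{t-1},R_{t-2}]$ is nilpotent, which contradicts the definition of $R_{t-1}$.

**Step 2: the subgroup $H^+$.** Apply Lemma 6 to $H_1=HN_0$ and $N_1$. The resulting kernel satisfies $[H_1^\circ,N_1]\le H_1\cap N_1<N_1$. So $H_1^\circ$ fixes a nonzero element $\lambda$ of the dual module $V^*$.

Put $H^+=G_\lambda$. Then $\delta_s(H^+)\le8\delta_s(H)+\eta$. Since $V^*$ is irreducible, the core of $H^+$ is $C_G(V)$. By Step 1, $H^+$ has depth $t-1$. This proves (ii). It remains to show that $V$ is $A$-exceptional.

**Step 3: the pointwise stabilizer of a submodule.** Put $\bar G=G/C_G(V)$. The image $M$ of $R_{t-3}$ in $\bar G$ is solvable. It is nonabelian, because $R_{t-2}$ acts nontrivially on $V$. By Lemma 1 there is $Q\trianglelefteq\bar G$, nilpotent of class at most $2$, with $Q\le M$ and $[Q,M]\ne1$. Since $O_p(\bar G)=1$, $Q$ is a $p'$-group.

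Put $U=V^*\otimes\overline{\mathbb F}_p$. A nontrivial normal subgroup of $\bar G$ fixes no nonzero vector of $V^*$, and hence none of $U$. In particular, $Q$ does not fix $\lambda$.

Apply Lemma 6 to $H^+$ and the preimage of $Q$ in $R_{t-3}$. The resulting kernel fixes every vector of the orbit $\lambda^Q$. Let $W$ be an irreducible $Q$-submodule of the span of $\lambda^Q$ in $U$. Let $P$ be the pointwise stabilizer of $W$ in $G$. Then $\delta_s(P)\le8\cdot161\eta+\eta<\frac13$, so
$$\Phi(s)<\tfrac32\,\phi(P). \tag{6}$$

Let $\theta\in\operatorname{Irr}(Q)$ be the Brauer character of $W$. Let $U_\theta$ be the corresponding homogeneous component of $U$, and let $S$ be its stabilizer in $G$. Then $P\le S$, and $P$ centralizes $Q/\ker\theta$.

Let $Z$ be the subgroup of elements of $Q$ that act as scalars on $W$, and put $Y=Q/Z$. Then $Y$ is abelian, $|Y|=\theta(1)^2$, and $S$ centralizes $Z/\ker\theta$.

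**Step 4: a small $S$-set.** We choose a transitive $S$-set $\Omega$ on which $P$ acts trivially and whose point stabilizers do not contain $R_s$. If $R_s\not\le S$, take a single point.

Suppose that $R_s\le S$. If $R_{t-4}$ centralized $Y$, it would induce an abelian group of automorphisms of $Q/\ker\theta$. Then $R_{t-3}$ would centralize $Q/\ker\theta$, so the nontrivial normal subgroup $[Q,M]$ of $\bar G$ would fix $W$ pointwise. This is impossible. So $R_{t-4}$ acts nontrivially on $Y$.

A group that centralizes all $S$-composition factors of $Y$ induces a nilpotent group on $Y$. Hence $R_{t-5}$ acts nontrivially on some $S$-composition factor $Y_0$ of $Y$. Since $t-5\ge s+k-1$, Lemma 2 applies to the group induced by $S$ on $Y_0$, with $L$ the image of $R_s$. It gives a set $\Omega$ as required, and an integer $d>d_0$ with
$$|\Omega|\le d^2,\qquad |Y:C_Y(b)|\ge|Y_0:C_{Y_0}(b)|\ge2^{d\mu(b)/5}\quad(b\in S). \tag{7}$$

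**Step 5: a conjugate of $A$.** In both cases (6) gives $\phi(S_\omega)\le\Phi(s)<\frac32\phi(P)$ for all $\omega\in\Omega$. So there is $g\in G$ such that $B=A^g\cap S$ and $B_0=A^g\cap P$ satisfy
$$\mathbb E_\omega w(B_\omega)<\tfrac32w(B_0).$$
Every $B_\omega$ contains $B_0$. Therefore $B_\omega=B_0$ for more than half of the points $\omega$.

It follows that $B_0$ is the kernel of $B$ on $\Omega$, that $|B:B_0|\le|\Omega|$, and that $\mu(b)>\frac12$ for every $b\in B\setminus B_0$.

Let $U_0=C_{U_\theta}(B_0)$. This space contains $W$. It is $B$-invariant because $B_0\trianglelefteq B$. It is $Q$-invariant because $B_0$ centralizes $Q/\ker\theta$. We claim that $B$ has a trivial composition factor on $U_0$.

If $R_s\not\le S$, then $B=B_0$ and the claim is clear. So assume that (7) holds. Let $\chi$ be the Brauer character of $B/B_0$ on $U_0$. A nonidentity $p$-regular element of $B/B_0$ has a $p$-regular preimage $b\in B\setminus B_0$.

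The subgroup $Q\langle\bar b\rangle$ of $\bar G$ is a $p'$-group. It stabilizes $\theta$ and is cyclic modulo $Q$. So each of its irreducible constituents $\psi$ on $U_0$ is an extension of $\theta$.

Take a complex representation affording $\psi$. Then $|\psi(\bar b)|^2$ is the trace of conjugation by $\bar b$ on the full matrix algebra. The images of coset representatives of $Z$ in $Q$ form a basis of this algebra, and $\bar b$ permutes this basis up to roots of unity. Thus $|\psi(\bar b)|^2\le|C_Y(b)|$, while $\psi(1)^2=|Y|$. By (7),
$$|\chi(b)|\le|Y:C_Y(b)|^{-1/2}\chi(1)\le2^{-d/20}\chi(1).$$

Let $\Psi$ be the character of the projective cover of the trivial $\overline{\mathbb F}_p[B/B_0]$-module. The multiplicity of the trivial Brauer character in $\chi$ is
$$\frac1{|B:B_0|}\sum_{\substack{b\in B/B_0\\ p\text{-regular}}}\chi(b)\overline{\Psi(b)}\ \ge\ \frac{\chi(1)\Psi(1)}{|B:B_0|}\left(1-d^2\,2^{-d/20}\right)>0 .$$
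This proves the claim.

**Step 6: conclusion.** The $A^g$-translates of $U_\theta$ span a submodule of $U$ isomorphic to $\operatorname{Ind}_B^{A^g}U_\theta$. Induction is exact, so this module has $\operatorname{Ind}_B^{A^g}1$ as a section. Hence $A^g$ has a trivial composition factor on $U$. This property is unaffected by conjugation, extension of scalars and duality. So $A$ has a trivial composition factor on $V$. ∎

## 6. Proofs of the main results

**Proof of Theorem B.** Put $b=2k+5$. Let $s\ge0$ satisfy $s+b\le h$. Call $s$ *clean* if every $A$-exceptional chief factor of $G$ between $R_{s+b}$ and $R_s$ is an $r$-group. For clean $s$, the group $R_s/R_{s+b}$ is solvable. We claim that every clean $s$ satisfies
$$\Phi(s+k+5)\le(1-\eta)\,\Phi(s). \tag{8}$$

Suppose not. Lemma 5, applied at $s+k+5$, gives a subgroup $H$ of depth $t$ with
$$s+k+6\le t\le s+b,\qquad\delta_s(H)\le2\eta .$$
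Proposition 7 gives an $A$-exceptional chief factor $V$, which is a $p$-group for some prime $p$. It also gives a subgroup $H^+$ of depth $t-1$, with core $C_G(V)$ and $\delta_s(H^+)\le17\eta$.

Apply Proposition 7 again, to $H^+$. It gives an $A$-exceptional chief factor $V_1$ that is a section of $R_{t-2}/(R_{t-2}\cap C_G(V))$. This group is isomorphic to a nilpotent normal subgroup of the irreducible linear group $G/C_G(V)$, so it is a $p'$-group.

Hence $V$ and $V_1$ are not both $r$-groups. Both lie between $R_{s+b}$ and $R_s$, which contradicts the assumption that $s$ is clean. This proves (8).

Consider the $\lfloor h/b\rfloor$ values $s=0,b,2b,\dots$ with $s+b\le h$. By the Jordan–Hölder theorem, at most $e$ of them are not clean. If $n$ of them are clean, then (8) and the monotonicity of $\Phi$ give
$$1\le(1-\eta)^n\,2^{\ell(A)}.$$
So $n\le\ell(A)/\eta$, and $h<b\,(\ell(A)/\eta+e+1)$. The theorem holds with $K_0=b/\eta$. ∎

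From now on put $K=3K_0$.

**Proof of Theorem A.** We may assume that $G\neq1$, so that $C\ne1$. Let $V=N_1/N_0$ be a $C$-exceptional factor of a fixed chief series of $G$. Then $C_V(C)\neq1$, by (F1) if $V$ is abelian and by (F3) if it is not.

By (F2), $CN_0/N_0$ is self-normalizing in $G/N_0$, so it contains $C_V(C)$. Thus $C\cap N_1>C\cap N_0$. This can happen for at most $\ell(C)$ factors of the series. Theorem B, with $A=C$ and any prime $r$, gives
$$h^*(G)\le K_0(2\ell(C)+1)\le K\ell(C).\qquad∎$$

**Proof of Corollary C.** Put $\Gamma=G\rtimes A$, and take a chief series of $\Gamma$ through $G$. Since $G\trianglelefteq\Gamma$, we have $h^*(G)\le h^*(\Gamma)$.

(1) The group $G$ is solvable by (F3). Since $N_G(A)=C_G(A)=1$, the subgroup $A$ is a Carter subgroup of $\Gamma$. Apply Theorem A.

(2) At most $\ell(A)$ factors of the series lie above $G$. At most $\mathbf c(G;A)$ of the factors below $G$ are $A$-exceptional. Theorem B gives
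$$h(G)\le K_0(2\ell(A)+\mathbf c(G;A)+1)\le K(\ell(A)+\mathbf c(G;A)).$$
In a coprime action, fixed points on invariant sections lift to $G$. So $C_G(A)=1$ implies $\mathbf c(G;A)=0$.

(3) A factor $V$ of the series that is not a $p$-group is an $A$-invariant $p'$-section of $G$, so $C_V(A)=1$. By (F3) it is abelian, and by (F1) it is not $A$-exceptional. Thus $G$ is solvable, and Theorem B applies with $r=p$ and $e=0$. ∎

**Remark.** Nilpotency cannot be dropped from Corollary C(1). Bell and Hartley [1] showed that every nonnilpotent group acts fixed-point-freely on solvable groups of arbitrarily large Fitting height. By Corollary C(2), the number of centralized composition factors in any such family grows at least linearly with the height.
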